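# Synthetic Einstein spaces and rough Ricci flows are smooth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an RCD(K,N) space satisfying Sturm's synthetic upper Ricci bound is a $C^{1,\alpha}$ weighted Riemannian manifold without boundary. The result is local and needs no non-collapsing assumption. In particular, synthetic Einstein spaces are smooth Einstein manifolds. We also prove that every compact rough Ricci flow in the sense of Erbar–Li–Schultz is a classical Ricci flow up to reparametrization. These results settle a conjecture of Z. Li for RCD spaces, and the conjecture of Erbar–Li–Schultz for compact rough flows.

## 1. Introduction

Throughout, $(X,d,m)$ is an RCD$(K,N)$ space with $N<\infty$, full support and more than one point. We write $H_t$ for the heat semigroup, $\nu_x^t$ for the heat kernel measure at $x$, and $\mathsf W$ for the quadratic Wasserstein distance. The lower Ricci bound gives $\mathsf W(\nu^t_x,\nu^t_y)\le e^{-Kt}d(x,y)$. Sturm [S] defined upper Ricci bounds by reversing this inequality infinitesimally. For $x\ne y$ put
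$$\vartheta^+(x,y)=-\liminf_{t\downarrow0}\frac1t\log\frac{\mathsf W(\nu_x^t,\nu_y^t)}{d(x,y)},\qquad \vartheta^*(o)=\limsup_{x,y\to o}\vartheta^+(x,y).$$
Then "Ric $\le L$" means $\vartheta^*\le L$. The basic question is which singularities a space with both bounds can have.

### Previous results

- On a smooth weighted manifold, $\vartheta^*$ is the top eigenvalue of $\mathrm{Ric}_f=\mathrm{Ric}+\operatorname{Hess}f$ (Sturm [S]).
- An RCD space that is an *exact cone*, with $\vartheta^*<\infty$ at the vertex, is Euclidean (Erbar–Sturm [ES]). This does not apply to tangent cones, because the limit defining $\vartheta^+$ is not uniform in $x,y$.
- Li [L] determined which cones over manifolds satisfy the weaker entropic two-sided bound; flat quotient cones do. He conjectured that $\vartheta^*(o)<\infty$ at an asymptotically conic singularity forces the link to be the unit sphere. He also left open whether $\vartheta^*=\infty$ at boundary points.
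- Manifold regularity is known under other hypotheses. Honda–Zhang [HZ] obtain a $W^{1,p}$ metric from a positive injectivity radius, and a smooth soliton if a Bochner identity holds too. Antonelli–Székelyhidi [AS] obtain a $C^{1,\alpha}$ metric on the regular set of a non-collapsed space that is smooth, with bounded Ricci curvature, off a set of codimension $>2$.

### New results

Write $\mathcal W^k=\bigcap_{p<\infty}W^{k,p}_{\rm loc}$. Thus $\mathcal W^2\subset C^{1,\alpha}$ for all $\alpha<1$.

**Theorem A.** *Let $X$ be an RCD$(K,N)$ space of essential dimension $n$. The open set $\{\vartheta^*<\infty\}$ is an $n$-manifold without boundary, covered by harmonic charts. In these charts, $d$ is locally the distance of a Riemannian metric $g$, and $m=e^{-f}\mathrm{vol}_g$, with $g,f\in\mathcal W^2$. Almost everywhere on this set,*
$$Kg\le \mathrm{Ric}_f\le\vartheta^*g,\qquad df\otimes df\le (N-n)(\mathrm{Ric}_f-Kg).$$

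**Corollary B.**

1. *A space is RCD$(K,N)$ for some finite $N$ and satisfies $\vartheta^*\le K$ if and only if it is a complete smooth manifold without boundary, with $\mathrm{Ric}=Kg$ and $m=c\,\mathrm{vol}_g$.*
2. *An RCD$(K,N)$ space that is also RCD$(\lambda,\infty)$ and satisfies $\vartheta^*\le\lambda$ is a smooth gradient Ricci soliton, $\mathrm{Ric}_f=\lambda g$.*
3. *In an RCD$(K,N)$ space, $\vartheta^*=\infty$ at every point that has a non-Euclidean tangent cone.*

Part 3 proves Li's conjecture for RCD spaces. These include compact conic manifolds of dimension at least three with Ricci curvature bounded below [BKMR]. It also gives $\vartheta^*=\infty$ on the boundary of any RCD manifold, such as a half-space. Li's examples show that Theorem A fails for the entropic upper bound.

For flows we use the setting of Kopfer–Sturm [KS]. Here $X$ is compact, $I$ is an open interval, and each $(X,d_t,m_t)$ is RCD$(K,N)$. Moreover $|\log (d_t/d_s)|\le C|t-s|$, and $m_t=e^{-\phi_t}m_*$ with $\phi$ Lipschitz on $I\times X$. Let $P_{t,s}$ be the heat propagator and $\hat P_{t,s}$ its dual on measures.

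Erbar–Li–Schultz [ELS] call this family a **rough Ricci flow** if two conditions hold.

- **(super)** $\mathsf W_s(\hat P_{t,s}\delta_x,\hat P_{t,s}\delta_y)\le d_t(x,y)$ for all $s<t$ and all $x,y$.
- **(sub)** For a.e. $t$ and every $\varepsilon>0$ there is an open cover of $X$ such that, for $x,y$ in a common member and $s<t$ close enough to $t$ (depending on $x,y$),
$$\mathsf W_s^2(\hat P_{t,s}\delta_x,\hat P_{t,s}\delta_y)\ge (1-\varepsilon(t-s))\,d_t^2(x,y).$$

They call it **non-collapsed** if, for some $N'<\infty$, all $s<t$ and all probability measures $\mu,\mu'$,
$$\mathsf W_s^2(\hat P_{t,s}\mu,\hat P_{t,s}\mu')\le \mathsf W_t^2(\mu,\mu')-\frac2{N'}\int_s^t\big[\mathrm{Ent}_r(\hat P_{t,r}\mu)-\mathrm{Ent}_r(\hat P_{t,r}\mu')\big]^2dr.\tag{1.1}$$
They showed that these notions characterize weighted and unweighted Ricci flows among *smooth* families. They conjectured that, for a non-collapsed flow, $m_t$ is a multiple of Hausdorff measure for a.e. $t$.

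**Theorem C.** *For every compact rough Ricci flow there are a smooth Ricci flow $(M^n,\bar g_t)_{t\in I}$ on a closed manifold and isometries $\iota_t:(X,d_t)\to(M,\bar g_t)$ depending continuously on $t$. If the flow is non-collapsed, then $\iota_t$ is independent of $t$, and $m_t=c_t\mathcal H^n_{d_t}$ for every $t$.*

The conjecture in [ELS] is also stated for their entropic "weak" flows, which we do not treat.

**Method.** The upper bound constrains every coupling of two heat kernels. The independent coupling shows that $d^2(x,\cdot)$ has bounded Laplacian (§3), and this produces charts (§4). An almost parallel coupling, combined with a limit at the diagonal, gives the sharp Ricci bound in a weak form (§5). For flows, solutions of the heat equation serve as coordinates (§6).

## 2. Tools

Put $d_x=d(x,\cdot)$. We use the following standard facts about RCD$(K,N)$ spaces.

**(F1)** The space is proper, geodesic and locally doubling, and it satisfies a local Poincaré inequality. For Lipschitz $u$, $|\nabla u|$ equals the local Lipschitz constant a.e. [Ch]; in particular $|\nabla d_x|=1$. There are Lipschitz cutoff functions with bounded Laplacian [MN]. On bounded sets, $\Delta d_x^2\le C$ weakly [G1].

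**(F2)** For $t\le1$ the heat kernel satisfies [JLZ]
$$\big(\mathsf p_t+\sqrt t\,|\nabla\mathsf p_t|+t|\Delta \mathsf p_t|\big)(x,\cdot)\le C\,m(B_{\sqrt t}(x))^{-1}e^{-d_x^2/(Ct)}.$$
The bound on $\Delta\mathsf p_t$ uses Davies' estimate for time derivatives. Also $H_td_z^2\le d_z^2+Ct(1+d_z^2)$, by [EKS, Theorem 4.1].

**(F3)** Let $u,v$ be Lipschitz with bounded Laplacians on an open set. Then $\langle\nabla u,\nabla v\rangle\in W^{1,2}_{\rm loc}$, with gradient bounded by $|\operatorname{Hess}u||\nabla v|+|\operatorname{Hess}v||\nabla u|$. For Lipschitz $\psi\ge0$ with compact support in that set,
$$\int\psi\big(|\operatorname{Hess}u|^2+K|\nabla u|^2\big)\le\int -\tfrac12\langle\nabla\psi,\nabla|\nabla u|^2\rangle+\psi(\Delta u)^2+\Delta u\,\langle\nabla\psi,\nabla u\rangle .$$
The same holds with $(\Delta u)^2/N$ in place of $|\operatorname{Hess}u|^2$ [G2, EKS].

**(F4)** Pointed normalized RCD$(K,N)$ spaces form a compact class. Along a convergent sequence, equi-Lipschitz functions with locally uniformly bounded values and Laplacians subconverge locally uniformly and strongly in $W^{1,2}_{\rm loc}$. Their Laplacians converge weakly [AH].

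**(F5)** An RCD$(0,N)$ space splits off a factor $\mathbb R$ if it contains a line [G3], or if it carries a harmonic function $b$ with $|\nabla b|=1$ [ABS].

**(F6)** Almost every pair $(x,y)$ is joined by a unique geodesic $\gamma_{xy}:[0,1]\to X$. For Borel $\beta\ge0$ and $r\le1$, the segment inequality holds (see [D]):
$$\int_{B_r\times B_r}\int_0^1\beta(\gamma_{xy}(a))\,da\,dm\,dm\le C\,m(B_r)\int_{B_{3r}}\beta\,dm.$$

We also use classical elliptic and parabolic regularity theory [GT, Lb].

## 3. The independent coupling

In §§3–4, fix $o$ with $\vartheta^*(o)<\infty$. Choose a ball $U$ around $o$ such that $\vartheta^+\le L$ for all distinct pairs in $U$, and a concentric ball $U'\Subset U$.

**Lemma 3.1.** *There is $\Lambda$ such that $|\Delta d_x^2|\le\Lambda$ on $U'$ for every $x\in U'$.*

*Proof.* The product coupling and (F2) give
$$\mathsf W^2(\nu_x^t,\nu_y^t)\le\int H_td_z^2(x)\,d\nu_y^t(z)\le(1+Ct)H_td_x^2(y)+Ct.$$
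Hence $u=d_x^2$ satisfies $\liminf_{t\downarrow0}(H_tu-u)(y)/t\ge-C$ at every $y\in U$, uniformly in $x\in U'$. For $y=x$ this is trivial.

Let $\chi\ge0$ be a cutoff as in (F1), supported in $U$ and equal to $1$ on $U'$. Put $v=\chi u$. At a point $y$,
$$H_tv-v=\chi\,(H_tu-u)+u\,(H_t\chi-\chi)+\int(\chi-\chi(y))(u-u(y))\,d\nu^t_y .$$
On $U$ the last two terms are $O(t)$. Outside $U$ we have $H_tv-v\ge0$. So for some $\Lambda>0$,
$$\liminf_{t\downarrow0}(H_tv-v)/t>-\Lambda\quad\text{at every point of }X.\tag{3.1}$$

The continuous function $F(y,t)=v(y)-H_tv(y)-\Lambda t$ on $X\times[0,1]$ vanishes at $t=0$ and is nonpositive off $\operatorname{spt}v$. Suppose it has a positive maximum at $(y,t)$. Then $H_s[F(\cdot,t-s)](y)\le F(y,t)$ for $0<s<t$. This says $H_sv(y)-v(y)\le-\Lambda s$, contradicting (3.1).

Thus $H_tv-v\ge-\Lambda t$, and so $\Delta v\ge-\Lambda$ weakly. (See [GMS] for general implications of this kind.) The upper bound is in (F1). ∎

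**Lemma 3.2.** *If $y_j\in U'$ and $r_j\to0$, and the $y_j$ stay in a fixed smaller concentric ball, then the normalized spaces $(X,d/r_j,y_j)$ converge to $\mathbb R^n$.*

*Proof.* Let $Y$ be a subsequential limit. It is RCD$(0,N)$. The bound in Lemma 3.1 is scale invariant, so $|\Delta d_q^2|\le\Lambda$ on $Y$ for every $q\in Y$, by (F4).

Write $Y=\mathbb R^k\times Z$, where $Z$ contains no line. Testing with product functions gives $|\Delta d_z^2|\le\Lambda+2k$ on $Z$ for each $z\in Z$. Suppose $Z$ is not a point. Then $|\Delta d_z|\le C/d_z$ off $z$.

If $Z$ is unbounded, let $z_j\to\infty$. By (F4), $d_{z_j}-d_{z_j}(z_0)$ subconverges to a harmonic function with gradient of norm one. This contradicts (F5).

If $Z$ is compact, put $\psi=(d_z-\max d_z+\varepsilon)_+$. For small $\varepsilon$,
$$m_Z(\psi>0)=\int\langle\nabla\psi,\nabla d_z\rangle=-\int\psi\,\Delta d_z\le C\varepsilon\, m_Z(\psi>0),$$
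which is absurd. So $Y=\mathbb R^k$ with $1\le k\le N$.

Consequently, for $r<r_0$, each rescaled ball $r^{-1}\bar B_r(y)$ is Gromov–Hausdorff close to exactly one of finitely many Euclidean unit balls. The rescaled ball depends continuously on $(y,r)$, which ranges over a connected set. Hence $k$ is constant, and it equals the essential dimension. ∎

## 4. Charts

This section follows Honda–Zhang [HZ] and Anderson–Cheeger [AC], who obtain Laplacian bounds from an injectivity radius bound. Since our hypothesis is different, we give the proof.

**Proposition 4.1.** *There is a harmonic chart $\Omega$ around $o$ in which $d$ is locally the distance of a metric $g\in\mathcal W^1$, and $m=w\,dx$ with $\log w\in\mathcal W^1$. The function $D=d^2$ belongs to $\mathcal W^2(\Omega\times\Omega)$.*

*Proof.* **Angles.** Let $\rho,\rho'$ be distance functions from points of $U'$. At distance at least $a$ from these points, with $a\le1$, their Laplacians are bounded by $C/a$ in $U'$. Since $|\nabla\rho|=1$, (F3) gives, for balls $B_{2r}$ in this region with $r\le a$,
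$$\frac1{m(B_r)}\int_{B_r}|\operatorname{Hess}\rho|^2\le \frac{C}{ar}.$$
By the Poincaré inequality, $\langle\nabla\rho,\nabla\rho'\rangle$ has mean oscillation at most $C(r/a)^{1/2}$ at scale $r$. By Campanato's argument it is $C^{1/2}$, with a scale-invariant bound.

Let $E\subset\mathbb R^n$ consist of the standard basis vectors $\mathbf e_i$ and the vectors $(\mathbf e_i+\mathbf e_j)/\sqrt2$, $i<j$. Blow up at $o$ and choose points converging to $-e$, for $e\in E$. By (F4) and the Hölder bound, sufficiently far along the sequence their distance functions $\rho_e$ have $\langle\nabla\rho_e,\nabla\rho_{e'}\rangle(o)$ as close to $e\cdot e'$ as we wish.

Fix such points. Put $\Phi=(\rho_{\mathbf e_1},\dots,\rho_{\mathbf e_n})$ and $g^{ij}=\langle\nabla\Phi^i,\nabla\Phi^j\rangle$. Near $o$ this matrix is positive definite. Let $g$ be its inverse.

**The map $\Phi$ is a chart.** Let $y_j\to y$ near $o$ and $r_j\to0$. By Lemma 3.2 and (F4), $(\Phi-\Phi(y_j))/r_j$ subconverges to a Lipschitz harmonic map on $\mathbb R^n$ with Gram matrix $g^{ij}(y)$. This is a linear isometry onto $(\mathbb R^n,g(y))$. Therefore
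$$|\Phi(y')-\Phi(y'')|_{g(y)}\big/d(y',y'')\to1\quad\text{as }y',y''\to y,\ y'\neq y''.\tag{4.1}$$
So $\Phi$ is bi-Lipschitz near $o$.

It is also open. For $z$ near $\Phi(y_0)$, the minimum of $|\Phi-z|$ over a small closed ball about $y_0$ is attained in the interior. The minimum is zero, because the blow-up of $\Phi$ at the minimum point is surjective. By (4.1), lengths of curves agree with their $g$-lengths, so $d$ is locally the distance of $g$.

**The measure.** Let $\mu$ be $m$ in this chart. For test functions $\psi$,
$$\int g^{ij}\partial_i\psi\,d\mu=-\int\psi\,\Delta\Phi^j\,d\mu .$$
Freezing $g^{ij}$ gives, for $\psi$ supported in a ball of radius $r$,
$$\Big|\int\partial_l\psi\,d\mu\Big|\le C\int\big(r^{1/2}|\partial\psi|+|\psi|\big)d\mu .$$
Let $\zeta_r$ be a standard mollifier and $w_r=\zeta_r*\mu$. We have $\partial_r\zeta_r(z)=-\operatorname{div}(z\zeta_r(z)/r)$. So the last estimate and doubling yield
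$$|\partial_rw_r|+|\partial_xw_r|\le Cr^{-1/2}w_r .$$
Thus $\log w_r$ converges uniformly, at rate $r^{1/2}$, to a function $\log w\in C^{1/2}$, and $\mu=w\,dx$. By (4.1) and (F1), the local Sobolev space is the usual one, and $\Delta=w^{-1}\partial_i(wg^{ij}\partial_j)$.

**Harmonic coordinates.** By Schauder theory, functions with bounded Laplacian are $C^{1,1/2}$. Solving Dirichlet problems with affine data on a small ball gives harmonic coordinates near $o$. In these, $g,w\in C^{1/2}$ and $\partial_i(wg^{ij})=0$. Hence
$$\Delta u=g^{ij}\partial_i\partial_ju\qquad(u\in W^{2,2}_{\rm loc}).$$
This has the following consequence.

**(R)** *A continuous $u\in W^{1,2}_{\rm loc}$ with $\Delta u\in L^p_{\rm loc}$ for all $p<\infty$ lies in $\mathcal W^2$.*

Indeed, solve the nondivergence Dirichlet problem on a ball with the same data [GT, Corollary 9.18]. The solution equals $u$ by the weak maximum principle.

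In particular $\rho_e\in\mathcal W^2$. Near $o$, the tensors $d\rho_e\otimes d\rho_e$ form a basis of the symmetric tensors. Solving the linear system $g^{ij}\partial_i\rho_e\,\partial_j\rho_e=1$, $e\in E$, gives $g\in\mathcal W^1$. Testing $\partial_i(wg^{ij})=0$ with $\psi g_{jl}$ then gives
$$\partial_l\log w=g^{ij}\partial_ig_{jl}.\tag{4.2}$$
Finally, $(\Delta_x+\Delta_y)D$ is bounded by Lemma 3.1. So (R), applied in the product chart, gives $D\in\mathcal W^2$. ∎

Define $f$ by $w=e^{-f}\sqrt{\det g}$.

## 5. The Ricci tensor

Since $D\in\mathcal W^2$, it has a second-order Taylor expansion at a.e. $(x,y)$, given by its weak derivatives. At such a point, take bases $(e_k)$ and $(e'_k)$ that are orthonormal for $g(x)$ and $g(y)$ respectively. Put
$$\mathcal L_\lambda=\Delta_xD+\Delta_yD+2\lambda\sum_k\partial_x\partial_yD(e_k,e'_k).$$

**Lemma 5.1.** *For $0<\lambda<1$ there are couplings $\pi_\tau$ of $\nu_x^\tau$ and $\nu_y^\tau$, with density at most $C_\lambda\tau^{-n}$ near $(x,y)$, such that*
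$$\int D\,d\pi_\tau=D(x,y)+\tau\mathcal L_\lambda+o(\tau).$$

*Proof.* Cut off the chart to obtain a Lipschitz map $\xi:X\to\mathbb R^n$ with bounded Laplacian that equals the chart near $x$ and $y$. Then $|H_\tau\xi-\xi|\le C\tau$ everywhere. At $x$ and $y$ this difference is $o(\tau)$, because $\xi$ is harmonic near them.

Put $Z_x=(\xi-\xi(x))/\sqrt\tau$. By the chain rule and (F2), the function $c(a)=H_{a\tau}(e^{\mathrm i\theta\cdot Z_x})(x)$ satisfies
$$c'=-g^{jl}(x)\theta_j\theta_l\,c+o(1)\quad\text{on }[0,1].$$
So the law of $Z_x$ under $\nu_x^{a\tau}$ tends to the centered Gaussian of covariance $2a\,g^{-1}(x)$. All moments converge, by (F2). The same holds at $y$.

By the gluing lemma, there are couplings of $\nu_x^{\lambda\tau}$ and $\nu_y^{\lambda\tau}$ under which $(Z_x,Z_y)$ converges in Wasserstein distance to $\sqrt{2\lambda}\sum_k\beta_k(e_k,e_k')$. Here the $\beta_k$ are independent standard normal variables.

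Now run the two heat flows independently for time $(1-\lambda)\tau$, and call the result $\pi_\tau$. The density bound follows from (F2). The mixed moment $\int Z_x\otimes Z_y$ changes by $O(\sqrt\tau)$, so it still tends to $2\lambda\sum_k e_k\otimes e'_k$.

Integrate the Taylor expansion of $D$, written in terms of $\xi$. The linear terms contribute $o(\tau)$ and the quadratic terms contribute $\tau\mathcal L_\lambda+o(\tau)$. For every $\varepsilon>0$ the remainder is at most $\varepsilon\varrho^2+C_\varepsilon\varrho^4$, where $\varrho$ is the distance to $(x,y)$. So it contributes $o(\tau)$. ∎

If $g,f\in\mathcal W^2$, Bochner's identity holds a.e. For the harmonic coordinate functions it reads
$$\tfrac12\Delta g^{ij}=Q^{ij}(g,\partial g)+\mathrm{Ric}_f^{ij},\qquad Q^{ij}=g^{ac}g^{bd}\Gamma^i_{ab}\Gamma^j_{cd}.\tag{5.1}$$
For a constant vector $v$, an orthonormal frame $(e_k)$ and vector fields $b=(b_k)$, put
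$$\mathcal S(v,b)=\Delta\big(g(v,v)\big)+\sum_k\big[4(\partial_{e_k}g)(v,b_k)+2g(b_k,b_k)\big].$$
Then (5.1) is equivalent to
$$\mathcal S(v,b)=-2\,\mathrm{Ric}_f(v,v)\quad\text{for }b_k=-\Gamma(e_k,v).\tag{5.2}$$
To check this, make $e_k$ the coordinate basis at a point by a linear change. Let $\Gamma_k$ be the matrix $(\Gamma^i_{kj})$, so that $\partial_kg=\Gamma_k+\Gamma_k^T$. Differentiating the inverse matrix in (5.1) gives
$$\Delta (g(v,v))=-2\,\mathrm{Ric}_f(v,v)+2\sum_k\big(|\Gamma_kv+\Gamma_k^Tv|^2-|\Gamma_k^Tv|^2\big).$$
The sum in $\mathcal S$ cancels the last term.

The expression $\mathcal S$ makes sense as a distribution already when $g\in\mathcal W^1$ and $b\in L^2_{\rm loc}$. The next proposition obtains it from the leading term of $D$ at the diagonal.

**Proposition 5.2.** *Let $B$ be a bounded Borel field of symmetric forms on $\Omega$. Suppose that, for a.e. $(x,y)$ near the diagonal and all orthonormal bases,*
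$$\mathcal L_1\ge-2\int_0^1B(\dot\gamma_{xy},\dot\gamma_{xy})\,da.\tag{5.3}$$
*Then $g,f\in\mathcal W^2$, and $\mathrm{Ric}_f\le B$ a.e.*

*Proof.* Let $(x,v)$ range over a compact subset of $\Omega\times\mathbb R^n$. For small $h>0$ put
$$F_h(x,v)=h^{-2}D(x,x+hv),\qquad \gamma=\gamma_{x,x+hv}.$$

**Step 1: convergence as $h\to0$.** We have $F_h\to F:=g_x(v,v)$ uniformly, and $\partial_vF_h$ is bounded. Applying (F6) on a cover by balls of radius comparable to $h$, with bounded overlap, gives
$$\iint\int_0^1\beta(\gamma(a))\,da\,dv\,dx\le C\|\beta\|_{L^1}\qquad(\beta\ge0).\tag{5.4}$$
The norm is taken on a fixed compact subset of $\Omega$.

Let $z$ be a unit vector and $s>0$ small. Using $\gamma+sz$ as a competitor, we get
$$\frac{F_h(x+sz,v)-F_h(x,v)}s\le C\int_0^1\beta_s(\gamma(a))\,da,\qquad\beta_s=\frac{|g(\cdot+sz)-g|}{s}.$$
The functions $\beta_s$ are bounded in $L^2$. Apply (5.4) to $\beta_s^2$, let $s\to0$, and use both $z$ and $-z$. This shows that $\partial_xF_h$ is bounded in $L^2$. Hence $F_h\rightharpoonup F$ in $W^{1,2}$.

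Next, $\dot\gamma/h$ has mean $v$, and its $g(x)$-energy tends to $g_x(v,v)$. So $\dot\gamma/h\to v$ in $L^2(0,1)$. It follows that
$$h^{-2}\int_0^1B(\dot\gamma,\dot\gamma)\,da\to B_x(v,v)\quad\text{in }L^1(dx\,dv).$$
This is immediate for continuous $B$. The general case follows by $L^1$ approximation and (5.4).

**Step 2: the limit inequality.** Let $e_k\in\mathcal W^1$ be the columns of $g^{-1/2}$. Let $A(x)$ be a smooth field of skew matrices. At $(x,x+hv)$ use the bases $e_k(x)$ and
$$e'_k=\sum_l\big(\exp hA(x)\big)_{kl}\,e_l(x+hv).$$
Put $b_k^h=(e'_k-e_k(x))/h$. Then $b^h_k\to b_k:=\partial_ve_k+\sum_lA_{kl}e_l$ in every $L^p$ with $p<\infty$, where $\partial_ve_k$ is the derivative of $e_k$ in direction $v$. The first derivatives of $b^h_k$ with respect to $v$ also converge in $L^p$, because they involve only translates of $\partial e_l$.

The map $(x,v)\mapsto(x,x+hv)$ is linear and sends $(e_k,b_k^h)$ to $(e_k,e'_k)$. Therefore
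$$h^{-2}\mathcal L_1=\Delta_xF_h+\sum_k\big[2\,\partial_x\partial_vF_h(e_k,b^h_k)+\partial_v^2F_h(b_k^h,b_k^h)\big].$$
Integrate against $\psi(x,v)w(x)$, where $\psi\ge0$ is a test function. Integrate the first term by parts once in $x$, and the other terms once in $v$. Each resulting term pairs a first derivative of $F_h$ with a factor converging strongly in $L^2$. So we may pass to the limit in (5.3). Undoing the integrations by parts gives, weakly,
$$\mathcal S(v,b)\ge-2B(v,v).\tag{5.5}$$

Both sides are polynomials in $v$. Hence (5.5) holds weakly in $x$ for each fixed $v$. For that $v$, write $\nabla_ve_k=\sum_l\omega_{kl}e_l$, where $\omega$ is skew. Let $A\to-\omega$ in $L^2_{\rm loc}$. This gives (5.5) with $b_k=-\Gamma(e_k,v)$.

**Step 3: regularity.** By (5.5), $\Delta(g(v,v))\ge-C(1+|\partial g|^2)$.

Apply (F3) to linear combinations of the coordinates. It shows that $\Delta g^{-1}-2Kg^{-1}$ is a measure with values in the nonnegative matrices. Test this measure with $\psi\,(gv)\otimes(gv)$, which is continuous and in $W^{1,2}$. This gives $\Delta(g(v,v))\le C(1+|\partial g|^2)$.

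Thus $\Delta g\in L^p_{\rm loc}$ for all $p<\infty$. By (R) and (4.2), $g,f\in\mathcal W^2$. Now (5.2) and (5.5) give $\mathrm{Ric}_f\le B$. ∎

**Proof of Theorem A.** If $\vartheta^+\le L$ near $o$, Lemma 5.1 gives $\mathcal L_\lambda\ge-2LD$. Let $\lambda\to1$ and apply Proposition 5.2 with $B=Lg$. This gives the regularity. Transition maps are $C^{3,\alpha}$ by Schauder theory. Letting $L$ run through the rationals gives $\mathrm{Ric}_f\le\vartheta^*g$ a.e.

Next apply (F3) to quadratic polynomials with rational coefficients. By Bochner's identity, at a.e. point and for every 2-jet $u$,
$$|\operatorname{Hess}u|^2+(\mathrm{Ric}_f-Kg)(\nabla u,\nabla u)\ge\tfrac1N\big(\operatorname{tr}\operatorname{Hess}u-df(\nabla u)\big)^2 .$$
The choices $\operatorname{Hess}u=0$ and $\operatorname{Hess}u=-df(\nabla u)\,g/(N-n)$ give the remaining two inequalities. If $N=n$, use larger values of $N$ and pass to the limit. ∎

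**Proof of Corollary B.** In part 2, the last argument with parameters $(\lambda,\infty)$ gives $\mathrm{Ric}_f\ge\lambda g$. Hence $\mathrm{Ric}_f=\lambda g$. Schauder bootstrapping in (5.1), together with (4.2), shows that $g$ and $f$ are smooth.

In part 1, Theorem A also gives $df=0$. The converse follows from [S]. Part 3 follows from Lemma 3.2. ∎

## 6. Rough Ricci flows

We use the following results from [KS, §§1.3 and 3].

- $P_{t,s}$ has a Markov kernel with a Gaussian upper bound as for $\mathsf p_t$ in (F2). The kernel solves the adjoint heat equation in the backward variables.
- For $u\in W^{1,2}$, the equation $\partial_tP_{t,s}u=\Delta_tP_{t,s}u$ holds in $L^2$ of space-time.
- Condition (super) implies
$$|\nabla P_{t,s}u|_t^2\le P_{t,s}|\nabla u|_s^2.\tag{6.1}$$

Constants below are locally uniform in time. Let $H^t$ and $\mathcal E_t$ be the *static* heat semigroup and Dirichlet form of the time-$t$ slice.

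**Lemma 6.1.** *Let $u$ be Lipschitz, $s<r\le t$, and $\tau=t-s\le1$. Then*

(a) $\|P_{r,s}u-H^t_{r-s}u\|_\infty\le C\tau^{5/4}\operatorname{Lip}u$,

(b) $\|\Delta_t(P_{t,s}u-H^t_\tau u)\|_\infty\le C\tau^{1/4}\operatorname{Lip}u$.

*Proof.* (a) Fix $x$, and assume $u(x)=0$ and $\operatorname{Lip}u=1$. For $s\le\sigma<r$ put
$$v=P_{\sigma,s}u,\qquad a=r-\sigma,\qquad \omega=dm_\sigma/dm_t,$$
and let $\mathsf p$ be the kernel of $H^t_a$ at $x$. Then $\operatorname{Lip}v\le C$, $|v(x)|\le C\sqrt\tau$ and $|\omega-1|\le C\tau$. With $q=v(\omega-1)$,
$$\frac d{d\sigma}\int v\,\mathsf p\,dm_\sigma=(\mathcal E_t-\mathcal E_\sigma)(v,\mathsf p)-\int q\,\Delta_t\mathsf p\,dm_t+\int v\,\mathsf p\,\partial_\sigma\omega\,dm_t .$$
By (F2), the first term is $O(\tau a^{-1/2})$ and the third is $O(\sqrt\tau)$. For the second, note that $\int\Delta_t\mathsf p\,dm_t=0$ and
$$|q-q(x)|\le C\tau d_x+C\sqrt\tau\min(\tau,d_x)\le C\tau\sqrt{d_x}.$$
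So the second term is $O(\tau a^{-3/4})$.

Integrating in $\sigma$ gives $O(\tau^{5/4})$. The endpoint values of $\int v\,\mathsf p\,dm_\sigma$ differ from $P_{r,s}u(x)$ and $H^t_{r-s}u(x)$ by $O(\tau^{3/2})$. This proves (a).

(b) Put $\tau_k=2^{-k}\tau$ and $z_k=H^t_{\tau_k}P_{t-\tau_k,s}u$. Then $z_0=H^t_\tau u$, and $z_k\to P_{t,s}u$ uniformly. By (a), $z_{k+1}-z_k$ is $H^t_{\tau_{k+1}}$ applied to a function bounded by $C\tau_k^{5/4}\operatorname{Lip}u$. By (F2), $\|\Delta_tH_a^t\|_{\infty\to\infty}\le C/a$. Summing over $k$ proves (b). ∎

### Proof of Theorem C

Call $t$ *good* if (sub) holds at $t$.

**Step 1: good slices are manifolds.** Let $\nu^\tau_x$ be the static heat kernel measures at time $t$, with $\tau=t-s$. Kantorovich potentials on the compact space $X$ are uniformly Lipschitz. So Lemma 6.1(a) gives
$$\mathsf W_s^2(\hat P_{t,s}\delta_x,\hat P_{t,s}\delta_y)=\mathsf W_s^2(\nu_x^\tau,\nu_y^\tau)+O(\tau^{5/4}).\tag{6.2}$$
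Since $\mathsf W_s\le e^{C\tau}\mathsf W_t$, every good slice satisfies $\vartheta^*\le C$. By Theorem A it is a closed manifold with $g_t,f_t\in\mathcal W^2$ and $|\mathrm{Ric}_{f_t}|+|\nabla f_t|\le C$. The dimension $n$ does not depend on $t$, because the slices are bi-Lipschitz equivalent.

**Step 2: uniform charts at all times.** We use Anderson's blow-up argument [A]. For good $t$, let $r(x,t)$ be the supremum of those $r\le1$ for which there is a harmonic chart onto $B_r(0)$, centered at $x$, with $\frac12\delta\le g\le2\delta$ and $r|\partial g|\le1$. It has a positive infimum on each good slice. In such charts, (5.1) and (4.2) give scale-invariant interior $W^{2,p}$ bounds for $g$ and for $f-f(x)$.

We claim that $r(x,t)$ has a positive lower bound over the good times of any sufficiently short compact interval $J$. Otherwise choose good $t_j\in J$ with $r_j=\inf_x r(x,t_j)\to0$, and points $x_j$ with $r(x_j,t_j)\le2r_j$.

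Rescale by $r_j^{-1}$. The chart bounds give a pointed $C^{1,\alpha}$ subsequential limit. Its weight is constant by Step 1. By (5.1) it is a complete smooth Ricci-flat manifold. Comparison with one fixed good slice shows that it is $e^{C|J|}$-bi-Lipschitz to $\mathbb R^n$.

Anderson's gap lemma [A, Lemma 3.1] says that a complete Ricci-flat manifold with volume ratios at least $1-\varepsilon(n)$ is Euclidean. So the limit is $\mathbb R^n$ if $J$ is short. Solve Dirichlet problems on large balls, with the Euclidean coordinates as boundary data. By Schauder estimates, this gives harmonic charts in which the rescaled metrics tend to $\delta$ in $C^1$. Hence $r(x_j,t_j)/r_j\to\infty$, a contradiction.

Good times are dense, and $d_t$ and $m_t$ are continuous in $t$. Passing these charts to the limit, *every* slice has harmonic charts of locally uniform size, with locally uniform $W^{2,p}$ bounds on $g_t$ and $f_t$.

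**Step 3: the equation.** The identity maps between slices are bi-Lipschitz. By Rademacher's theorem, all the $g_t$ are therefore measurable tensors on one Lipschitz manifold. The map $t\mapsto g_t$ is Lipschitz into $L^\infty$. So it is differentiable in $L^2$ at a.e. $t$, with bounded derivative $\dot g_t$. We claim that
$$\dot g_t=-2\,\mathrm{Ric}_{f_t}\quad\text{a.e., for a.e. }t.\tag{6.3}$$
Fix a good time $t$ of differentiability.

*The inequality $\geq$.* Let $u$ be smooth and compactly supported in a harmonic chart at time $t$. Both $z=u$ and $z=|\nabla u|_t^2$ are Lipschitz and lie in the domain of $\Delta_t$. For these, Lemma 6.1(a) gives
$$P_{t,s}z=z+\tau\Delta_tz+o(\tau)\quad\text{in }L^2.$$
Also $|\nabla u|_s^2=|\nabla u|_t^2+\tau\dot g_t(\nabla u,\nabla u)+o(\tau)$ in $L^2$, and $P_{t,s}\to\mathrm{Id}$ strongly in $L^2$.

The left side of (6.1) is at least $|\nabla u|_t^2+2\langle\nabla(P_{t,s}u-u),\nabla u\rangle_t$. Integrate (6.1) against a nonnegative test function, integrate this cross term by parts, and compare terms of order $\tau$. The result is
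$$2\langle\nabla\Delta_tu,\nabla u\rangle_t\le\Delta_t|\nabla u|_t^2+\dot g_t(\nabla u,\nabla u).$$
Bochner's identity and the 2-jet argument from Theorem A give $\dot g_t\ge-2\,\mathrm{Ric}_{f_t}$.

*The inequality $\leq$.* The function $D_t(x,y)=d_t^2(x,y)$ is Lipschitz in all variables. For a.e. $t$ and a.e. $(x,y)$, the point $(t,x,y)$ is a Lebesgue point of $\dot D$ with respect to parabolic cylinders.

The couplings $\pi_\tau$ of Lemma 5.1 have density $O(\tau^{-n})$ and are tight at scale $\sqrt\tau$. Hence, at such a point,
$$\int D_s\,d\pi_\tau=\int D_t\,d\pi_\tau-\int_s^t\!\!\int\dot D_\sigma\,d\pi_\tau\,d\sigma=D_t+\tau(\mathcal L_\lambda-\dot D_t)+o(\tau).$$
By (sub) and (6.2), letting $\lambda\to1$, we get $\mathcal L_1\ge\dot D_t-\varepsilon D_t$ a.e. near the diagonal.

Let $\gamma$ be the $d_t$-geodesic from $x$ to $y$. By (F6), for a.e. pair it spends zero time in any given null set. So, for each $s$ and a.e. pair,
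$$D_s-D_t\le\int_0^1(g_s-g_t)(\dot\gamma,\dot\gamma)\,da.$$
Divide by $\tau$ and let $s\uparrow t$ along a sequence, using (F6) again. This gives $\dot D_t\ge\int_0^1\dot g_t(\dot\gamma,\dot\gamma)\,da$ for a.e. pair.

Proposition 5.2 now applies with $B=\frac12(\varepsilon g_t-\dot g_t)$. Letting $\varepsilon\to0$ proves (6.3).

**Step 4: heat coordinates.** Fix $(x_1,t_1)\in X\times I$. Let $u^0:X\to\mathbb R^n$ be a cut-off harmonic chart at $x_1$ for time $t_1$. For $t_0<t_1$ put $u_t=P_{t,t_0}u^0$.

As $t_0\uparrow t_1$, Lemma 6.1 shows that $u_{t_1}\to u^0$ uniformly, with $\Delta_{t_1}u_{t_1}$ bounded. So the convergence is in $C^1$. Fix $t_0$ such that $du_{t_1}(x_1)$ is invertible.

For $t$ near $t_1$, Lemma 6.1(b) and (F2) bound $\partial_tu=\Delta_tu_t$. Thus $u$ is Lipschitz in space-time, and $u_t$ is bounded in $W^{2,p}$ in the charts of Step 2.

Put $z=(u_{t+h}-u_t)/h$, which is uniformly bounded. Subtract the weak heat equations at times $t+h$ and $t$, and test with $z$. Since the coefficients are Lipschitz in time,
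$$\tfrac12\tfrac d{dt}\int|z|^2dm_{t+h}+\mathcal E_{t+h}(z,z)\le C+C\,\mathcal E_{t+h}(z,z)^{1/2}.$$
Therefore $\partial_tu\in L^2_tW^{1,2}$. By elliptic regularity, $u\in L^2_tW^{3,2}$, with norms taken in the charts of Step 2.

Let $G^{ij}=\langle\nabla u^i,\nabla u^j\rangle_t$. It is uniformly Hölder in space and has $\partial_tG\in L^2$, so it is jointly continuous. Bochner's identity and (6.3) give
$$(\partial_t-\Delta_t)G^{ij}=-2\langle\operatorname{Hess}u^i,\operatorname{Hess}u^j\rangle\quad\text{a.e.}\tag{6.4}$$

Near $(x_1,t_1)$ the matrix $G$ is uniformly positive definite. With the uniform $C^{1,\alpha}$ bounds, this makes $(x,t)\mapsto(y,t)=(u_t(x),t)$ a bi-Lipschitz space-time chart. We call it a *heat chart*.

In a heat chart the inverse metric $g^{ij}$ equals $G^{ij}$. The operator $\partial_t-\Delta_t$ becomes $\partial_t-g^{ab}\partial_a\partial_b$, because it annihilates the coordinates $y^a$. The chain rule applies since $G$ is $W^{1,2}$ in space-time and $L^2_tW^{2,2}$ in space, while $u_t$ and its inverse are bounded in $W^{2,p}$. Thus (6.4) becomes
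$$\partial_tg^{ij}-g^{ab}\partial_a\partial_bg^{ij}=-2Q^{ij}(g,\partial g).\tag{6.5}$$
This is the Ricci–DeTurck equation with flat background.

The solution is continuous and lies in $W^{2,1}_2$, and the right side lies in $L^p$ for every $p<\infty$. Parabolic $L^p$ theory gives $g\in W^{2,1}_p$ for all $p<\infty$, so $\partial g$ is Hölder. Schauder bootstrapping shows that $g$ is smooth in $(y,t)$.

**Step 5: the smooth flow.** The coordinates of one heat chart, read in another, solve $\partial_tz=g^{ab}\partial_a\partial_bz$. Hence they are smooth. So heat charts make $X\times I$ a smooth manifold. On it $t$ is a proper submersion, and $g_t$ is a smooth family of metrics on the fibers.

Let $\Delta_g$ be the unweighted Laplace–Beltrami operator. In a heat chart put
$$T=\partial_t+(\Delta_gy^a)\,\partial_a .$$
Then $T-\Delta_g=\partial_t-g^{ab}\partial_a\partial_b$. So $Tz=\Delta_gz$ for the coordinates $z$ of every heat chart, and $Tt=1$. This shows that $T$ is a globally defined vector field.

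Write $\mathcal L_T$ for the Lie derivative. The smooth Bochner formula gives
$$(T-\Delta_g)g^{ij}=-(\mathcal L_Tg+2\,\mathrm{Ric})(\nabla y^i,\nabla y^j)-2Q^{ij}.$$
Comparison with (6.5) yields $\mathcal L_Tg=-2\,\mathrm{Ric}$. The flow of $T$ therefore identifies the fibers with a fixed closed manifold $M$ carrying a smooth Ricci flow. This defines $\iota_t$.

**Step 6: the non-collapsed case.** Fix a good $t$ and a point $x$. Choose a harmonic chart at time $t$, centered at $x$, with $g_t(x)=\delta$. Let $k_\tau$ be the density of $\hat P_{t,t-\tau}\delta_x$ with respect to $m_{t-\tau}$. Put $q_\tau(z)=\tau^{n/2}k_\tau(\sqrt\tau z)$.

By Lemma 6.1(a) and the Gaussian limit in the proof of Lemma 5.1,
$$q_\tau\rightharpoonup e^{f_t(x)}(4\pi)^{-n/2}e^{-|z|^2/4}.$$
The $q_\tau$ obey a uniform Gaussian upper bound. They are also locally equicontinuous by the De Giorgi–Nash estimate, since the adjoint equation is uniformly parabolic with bounded measurable coefficients in this chart. So the convergence is locally uniform, and the tails are controlled. It follows that
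$$\mathrm{Ent}_{t-\tau}(\hat P_{t,t-\tau}\delta_x)=-\tfrac n2\log(4\pi e\tau)+f_t(x)+o(1).$$

Insert this into (1.1) for $\delta_x,\delta_y$ and compare with (sub). For $x,y$ in a common member of the cover,
$$\tfrac2{N'}\,|f_t(x)-f_t(y)|^2\le\varepsilon\, d_t^2(x,y).$$
As $\varepsilon$ is arbitrary, $f_t$ is constant on $X$. This holds for all good $t$, and then for all $t$ by the limit in Step 2. Hence $m_t=c_t\mathcal H^n_{d_t}$ and $\Delta_t=\Delta_{g_t}$.

For every heat chart we now have $\partial_tu_t(x)=(Ty)(x,t)$ for a.e. $(x,t)$. The right side is continuous and $u$ is Lipschitz, so this holds everywhere. The curves $t\mapsto(x,t)$ are therefore the integral curves of $T$, and $\iota_t$ is independent of $t$. ∎
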